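# Minimax rates for primary and subsidiary performance metrics under optimal policies

Claude

*Autonomous unpublished manuscript*

**Abstract.** A policy that is optimal for a primary outcome must usually be judged on subsidiary outcomes too. We determine how accurately this can be done with $d$ covariates, Hölder smoothness $s>1$, and a regular decision boundary. Let $\varepsilon_n=(\log n/n)^{s/(2s+d)}/\log n$. If the subsidiary treatment effect vanishes on the boundary, as it does when the target is the optimal value itself, the minimax rate is $n^{-1/2}+n^{-4s/(4s+d+1)}+\varepsilon_n^{s+1}$. Root-$n$ estimation is therefore possible exactly when $d\le\min\{4s-1,2s^2\}$, whereas the standard guarantees require $d<2s$. We give an estimator that is efficient throughout this region, except possibly when $d=4s-1$. If the effect need not vanish, the minimax rate is $n^{-s/(2s+1)}+n^{-(4s-2)/(4s+d+1)}+\varepsilon_n^{s}$. All upper and lower bounds match up to constants, apart from a factor $\log n$ in the last rate at the single pair $(s,d)=(2,6)$.

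## 1 Introduction

### 1.1 Literature review

Before adopting an individualized policy, a decision maker wants to know what it will achieve. The most studied summary is the optimal value, the mean outcome under the best policy. One-step and targeted estimators of this quantity are efficient when the optimal policy is unique and the conditional average treatment effect (CATE) is estimated well enough [1–3]. Smoothing the maximum provides another route [4]. When the CATE has nonzero gradient on the decision boundary, the standard requirement is a CATE error of $o(n^{-1/4})$ [3, 5]. With $s$ derivatives in dimension $d$, this means $d<2s$.

Li, Nassif and Luedtke [6] ask how the optimal policy performs on a subsidiary outcome, such as a side effect or a cost. They prove that the one-step estimator is efficient under a margin condition linking the two outcomes. Without that condition, they give conservative two-stage intervals for restricted policy classes. They do not study the best attainable accuracy over a smoothness class.

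The closest results are those of Chen and Gao [7] and Chen, Chen and Gao [5]. They treat such metrics as integrals over an upper contour set with a regular boundary. They prove the lower bound $n^{-s/(2s+1)}$ and attain it by sieve methods when $s$ is large enough relative to $d$. Qiao [8] obtained the same rate for surface integrals when $s\ge d+1$. Munch and Gerds [9] study the distribution function of the CATE, and Bonvini, Kennedy and Keele [10] give minimax rates for the contour set itself.

To our knowledge, it was not known how much smoothness the rates $n^{-1/2}$ and $n^{-s/(2s+1)}$ require in this model, or what replaces them when they fail. We answer both questions.

Several of our tools come from the literature on nonlinear functionals. Lepski, Nemirovski and Spokoiny [11] combined Fourier approximation with unbiased estimation; see also [12, 13]. Keeping only selected interactions between resolution levels goes back to [14, 15]. Our lower bounds use random signs [16, 17] and moment matching [11, 18]. The new step is to follow the interactions of every order near an unknown boundary and to identify the three that matter.

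### 1.2 Notation and objectives

We observe $n$ independent copies of $O=(X,A,Y^\star,Y^\dagger)\sim P$. The feature $X\in\mathcal X=[0,1]^d$ has density $f$. The action $A\in\{0,1\}$ has propensity $p(a\mid x)$. The primary outcome $Y^\star$ and the subsidiary outcome $Y^\dagger$ lie in $[-1,1]$. Put
$$f_a=f\,p(a\mid\cdot),\qquad \mu_a^\star(x)=E[Y^\star\mid A=a,X=x],\qquad \mu_a^\dagger(x)=E[Y^\dagger\mid A=a,X=x].$$
All these functions are unknown. The primary and subsidiary CATEs are $q=\mu_1^\star-\mu_0^\star$ and $g=\mu_1^\dagger-\mu_0^\dagger$. The optimal policy is $\pi^*=1\{q>0\}$, and our target is
$$\psi(P)=\int f\,\big(\mu_0^\dagger+g\,1\{q>0\}\big).$$
Taking $Y^\dagger=Y^\star$ gives the optimal value. Taking $Y^\dagger=A$ gives the share of the population that should be treated.

Let $\|u\|_{C^s}$ be the maximum of the sup-norms of the derivatives of $u$ of order at most $\lceil s\rceil-1$ and the $(s-\lceil s\rceil+1)$-Hölder constants of those of top order. Fix $s>1$, $d\ge1$, $L\ge2$ and $0<c_0\le1/8$.

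**Condition 1 (Smoothness and positivity).** For $a=0,1$, we have $f_a\ge c_0$, and $f_a,\mu_a^\star,\mu_a^\dagger$ have $C^s$ norm at most $L$.

**Condition 2 (Regular decision boundary).** For all $x\in\mathcal X$,
$$|q(x)|+\max_i x_i(1-x_i)|\partial_iq(x)|\ge c_0.$$

This is a uniform version of the regular level set assumption in [5, 7]. The weights allow the decision boundary to meet the faces of the cube, provided it does so transversally.

Let $\mathcal M_0$ consist of the distributions satisfying Conditions 1 and 2. Our objective is to find the order of
$$\mathcal R_n(\mathcal M)=\inf_{\hat\psi}\sup_{P\in\mathcal M}\big\{E_P(\hat\psi-\psi(P))^2\big\}^{1/2}$$
for $\mathcal M_0$ and for the submodel in which the margin condition of [6] holds. Throughout,
$$\varepsilon_n=\frac1{\log n}\Big(\frac{\log n}{n}\Big)^{s/(2s+d)}.$$
Unless stated otherwise, constants $c,C$ and those implicit in $\lesssim$ and $\asymp$ depend only on $(s,d,L,c_0)$, and $n$ is large.

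Section 2 treats the submodel and Section 3 the full model. Section 4 constructs the estimator. Proofs are in the appendices.

## 2 Root-$n$ inference under a margin assumption

**Condition 3 (No subsidiary effect on the boundary).** $g(x)=0$ whenever $q(x)=0$.

Let $\mathcal M_1\subset\mathcal M_0$ be the submodel satisfying Condition 3. It contains every $P\in\mathcal M_0$ with $Y^\dagger=Y^\star$. It is also exactly the part of $\mathcal M_0$ covered by the margin condition of [6].

**Lemma 1.** *If $P\in\mathcal M_1$, then $|g|\le C|q|$. A distribution $P\in\mathcal M_0$ lies in $\mathcal M_1$ if and only if there are $C_1>0$ and $\zeta>2$ such that $P\{|g(X)|\ge C_1t|q(X)|\}\le t^{-\zeta}$ for all $t>1$.*

**Theorem 1 (Minimax rate under the margin condition).** *For every $s>1$ and $d\ge1$,*
$$\mathcal R_n(\mathcal M_1)\asymp n^{-1/2}+n^{-\frac{4s}{4s+d+1}}+\varepsilon_n^{\,s+1}.$$
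*The same rate holds for the optimal value, that is, on the submodel where $Y^\dagger=Y^\star$. In both cases, root-$n$ estimation is possible if and only if*
$$d\le\min\{4s-1,\;2s^2\}.$$

For example, let $s=2$. The first term determines the rate for $d\le7$, the second for $8\le d\le11$, and the third for $d\ge12$. The $n^{-1/4}$ requirement covers only $d\le3$. Theorem 1 of [6] requires a CATE error of $o(n^{-1/3})$ in this model, which covers only $d=1$.

The canonical gradient identified in [6, Lemma 1] is
$$D_P(O)=\frac{1\{A=\pi^*(X)\}}{p(A\mid X)}\{Y^\dagger-\mu_A^\dagger(X)\}+\mu_{\pi^*(X)}^\dagger(X)-\psi(P).$$

**Theorem 2 (Efficiency).** *If $d<4s-1$ and $d\le2s^2$, the estimator $\hat\psi_n$ of Section 4 satisfies*
$$\sup_{P\in\mathcal M_1}n\,E_P\Big(\hat\psi_n-\psi(P)-\frac1n\sum_{i=1}^nD_P(O_i)\Big)^2\to0 .$$

If $PD_P^2>0$, Wald intervals are therefore asymptotically valid with any consistent estimate of this variance.

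The first-order theory does not need a smooth covariate density, whereas we assume one. Some such assumption is necessary to go beyond $d=2s$.

**Proposition 1 (Rough covariate densities).** *Let $0<t<s-1$, and require only $\|f_a\|_{C^t}\le L$ in place of $\|f_a\|_{C^s}\le L$. Then the minimax risk for the optimal value is at least $c_t\varepsilon_n^{2+t}$ for some $c_t>0$. In particular, root-$n$ estimation requires $d\le2s(1+t)$.*

## 3 Inference without a margin assumption

**Theorem 3 (Minimax rate in the full model).** *For every $s>1$ and $d\ge1$ with $(s,d)\ne(2,6)$,*
$$\mathcal R_n(\mathcal M_0)\asymp n^{-\frac{s}{2s+1}}+n^{-\frac{4s-2}{4s+d+1}}+\varepsilon_n^{\,s}.$$
*At $(s,d)=(2,6)$, where the three exponents coincide, $n^{-2/5}\lesssim\mathcal R_n(\mathcal M_0)\lesssim n^{-2/5}\log n$. The same statements hold for the treated share, that is, when $Y^\dagger=A$.*

Apart from this one pair, the rate $n^{-s/(2s+1)}$ of [5, 7] is thus attainable exactly when
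$$d\le\min\{4s-1-2/s,\;2s^2-s\}.$$
All three regimes occur. For $s=3$ they are $d\le10$, $11\le d\le57$ and $d\ge58$. The lower bounds in Theorems 1 and 3 already hold in a randomized trial with $f=1$ and $p=1/2$ known.

The first term in Theorem 3 comes from moving the whole boundary. The second comes from ripples that cancel to first order but not to second order.

The third term has a different source. Along a line crossing the boundary, adding $u$ to $q$ moves the boundary to $q^{-1}(-u)$. This inverse is no smoother than $q$. Smoothness therefore enters twice, once in the accuracy with which $q$ can be learned and once in the regularity of $\psi$ as a function of $q$. This gives the exponent $s^2/(2s+d)$. Condition 3 supplies one more derivative, which explains the power $s+1$ in Theorem 1. Related barriers are known for the worst functional of a given smoothness [19]. Here the functional is fixed, and its roughness comes from the unknown CATE.

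**Corollary 1 (Length of confidence intervals).** *Fix $\alpha\in(0,1/2)$. Among intervals with coverage at least $1-\alpha$ throughout $\mathcal M_1$, or throughout $\mathcal M_0$, the smallest worst-case expected length obeys the bounds of Theorem 1 or Theorem 3, respectively. The constants also depend on $\alpha$.*

## 4 A multiscale estimator

### 4.1 Overview of the method

Fix $\nu\in\{0,1\}$, work in $\mathcal M_\nu$, and put $\beta=s+\nu$ and $R=\lfloor\beta\rfloor+1$. Define
$$Z=\big(1\{A=a\},\,1\{A=a\}Y^\star,\,1\{A=a\}Y^\dagger\big)_{a=0,1}\in\mathbb R^6,\qquad\theta(x)=f(x)E[Z\mid X=x].$$
Then $\theta=(f_a,f_a\mu_a^\star,f_a\mu_a^\dagger)_{a=0,1}$ is linear in $P$, and $\|\theta\|_{C^s}\le C$.

The quantities $f\mu_0^\dagger$, $fg$ and $q$ are rational functions of $\theta$ whose denominators are at least $c_0$. Multiply these rational functions by a fixed smooth cutoff that equals one near all possible values of $\theta$. This gives $U,W,G\in C_c^\infty(\mathbb R^6)$ with $U(\theta)=f\mu_0^\dagger$, $W(\theta)=fg$ and $G(\theta)=q$. Hence
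$$\psi(P)=\int\Phi(\theta(x))\,dx,\qquad\Phi=U+W\,1\{G>0\}.$$

We replace $\Phi$ by a band-limited function and expand it around a coarse projection of $\theta$. Every term of the expansion has an exactly unbiased estimator. We estimate the terms whose noise bound is below their size bound, and discard the others.

### 4.2 Construction and error bound

**Tuning.** Set $M=c_*\log n$, for a sufficiently small constant $c_*>0$, if
$$\frac{s\beta}{2s+d}<\min\Big\{\frac{\beta}{2s+1},\frac{4s-2+2\nu}{4s+d+1}\Big\}.\tag{1}$$
Otherwise set $M=1$. Let $h$ be the largest power of two not exceeding $(M/n)^{1/(2s+d)}$. Put $\varepsilon=h^s/M$ and $\ell_j=2^{-j}h$, and let $J$ be the largest integer with $\ell_J\ge\varepsilon$.

**Smoothing.** Let $\kappa$ be a real Schwartz function on $\mathbb R^6$ whose Fourier transform is supported in the unit ball and equals one near zero. Thus $\int\kappa=1$, and all other moments vanish. Put $\kappa_\varepsilon=\varepsilon^{-6}\kappa(\cdot/\varepsilon)$ and $\Phi_\varepsilon=\Phi*\kappa_\varepsilon$. Then
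$$\Phi_\varepsilon(y)=\int e^{\mathrm i\xi\cdot y}\,\Xi(\xi)\,d\xi$$
for a bounded, compactly supported function $\Xi$.

**Projections.** Tensor products of the boundary-corrected wavelets of [20] give orthogonal projections $S_\ell$ on $L^2(\mathcal X)$, for small dyadic $\ell$, with the following properties. They reproduce polynomials of degree at most $R$. Their symmetric kernels $K_\ell(x,x')$ vanish for $|x-x'|>C\ell$ and satisfy $|\partial_x^\alpha K_\ell|\le C\ell^{-d-|\alpha|}$ for $|\alpha|\le R+1$. Set
$$K^0=K_h,\qquad K^j=K_{\ell_j}-K_{\ell_{j-1}}\ \ (j\ge1),\qquad\theta^j(x)=E[ZK^j(x,X)].$$

**Expansion.** For $\mathbf j=(j_1,\dots,j_k)$, write $|\mathbf j|=\sum_lj_l$ and $\ell_{\mathbf j}=\min_l\ell_{j_l}$. For $k=0$, these are $0$ and $h$. Since $\Phi_\varepsilon$ is entire,
$$\int\Phi_\varepsilon(S_{\ell_J}\theta)=\sum_{k\ge0}\frac1{k!}\sum_{\mathbf j\in\{1,\dots,J\}^k}T_{\mathbf j},\qquad T_{\mathbf j}=\int\nabla^k\Phi_\varepsilon(\theta^0)[\theta^{j_1},\dots,\theta^{j_k}].\tag{2}$$
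Call $\mathbf j$ *retained* if $k\le\nu$ or $2^{(2s+d)|\mathbf j|}\ell_{\mathbf j}^{\,d-1}\le1$. Only finitely many indices are retained.

**Estimation.** Let $\bar n=n-n^{2/3}$, and draw $N\sim\mathrm{Poisson}(\bar n)$ independently of the data. With $v^j_{x,\xi}(O)=\mathrm i\,(\xi\cdot Z)K^j(x,X)$, define
$$\hat T_{\mathbf j}=\iint\Xi(\xi)\,\frac{\partial^k}{\partial t_1\cdots\partial t_k}\prod_{i=1}^N\Big\{1+\frac1{\bar n}\Big(v^0_{x,\xi}+\sum_{l=1}^kt_lv^{j_l}_{x,\xi}\Big)(O_i)\Big\}\bigg|_{t=0}\,d\xi\,dx .$$
Let $\hat T$ be the sum of $\hat T_{\mathbf j}/k!$ over the retained indices. It is real by symmetry in $\xi$. Our estimator is
$$\hat\psi_n=\frac{\bar n}{N}\,\hat T\quad\text{if } n/2\le N\le n,\qquad\hat\psi_n=0\quad\text{otherwise}.$$

**Theorem 4 (Error of the estimator).** *Let $r_{n,\nu}=n^{-\beta/(2s+1)}+n^{-(4s-2+2\nu)/(4s+d+1)}+\varepsilon_n^\beta$, and let $\|\cdot\|_2$ denote root mean square. The following hold uniformly over $\mathcal M_\nu$.*

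1. *If $\nu=0$, then $\|\hat\psi_n-\psi(P)\|_2\le Cr_{n,0}$, with an extra factor $\log n$ when $(s,d)=(2,6)$.*
2. *If $\nu=1$, then $\|\hat\psi_n-\psi(P)-n^{-1}\sum_{i\le n}D_P(O_i)\|_2\le Cr_{n,1}+o(n^{-1/2})$.*

## 5 Discussion

On a regular boundary, the margin condition of [6] says that the action has no subsidiary effect on people for whom the primary decision is a tie. Theorems 1 and 3 quantify what this assumption buys at every smoothness level above one. They also show that the usual $n^{-1/4}$ requirement is not the limit for inference on the optimal value.

The estimator is a theoretical construction. It uses the constants of the model, and we have not studied it numerically. Adaptation to unknown smoothness, matching rates when the nuisance functions have different smoothness levels, and the logarithm at $(s,d)=(2,6)$ are not settled here. Our results do not cover restricted policy classes or nonunique optimal policies, both of which the two-stage intervals of [6] allow.

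## References

1. J. M. Robins. Optimal structural nested models for optimal sequential decisions. *Proc. Second Seattle Symposium in Biostatistics*, 2004.
2. M. J. van der Laan and A. R. Luedtke. Targeted learning of the mean outcome under an optimal dynamic treatment rule. *J. Causal Inference*, 2015.
3. A. R. Luedtke and M. J. van der Laan. Statistical inference for the mean outcome under a possibly non-unique optimal treatment strategy. *Ann. Statist.*, 2016.
4. J. Whitehouse, M. Austern and V. Syrgkanis. Inference on optimal policy values and other irregular functionals via smoothing. Preprint, 2025.
5. X. Chen, Z. Chen and W. Y. Gao. Inference on welfare and value functionals under optimal treatment assignment. arXiv:2510.25607.
6. Z. Li, H. Nassif and A. Luedtke. Estimation of subsidiary performance metrics under optimal policies. arXiv:2401.04265.
7. X. Chen and W. Y. Gao. Thin sets are not equally thin: minimax learning of submanifold integrals. arXiv:2507.12673.
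8. W. Qiao. Nonparametric estimation of surface integrals on level sets. *Bernoulli*, 2021.
9. A. Munch and T. A. Gerds. Nonparametric inference for sublevel-set probabilities of conditional average treatment effect functions. arXiv:2605.15373.
10. M. Bonvini, E. H. Kennedy and L. Keele. Minimax optimal subgroup identification. arXiv:2306.17464.
11. O. Lepski, A. Nemirovski and V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields*, 1999.
12. C. Butucea, M. Mougeot and K. Tribouley. Functional approach for excess mass estimation in the density model. *Electron. J. Stat.*, 2007.
13. F. Zhou and P. Li. A Fourier analytical approach to estimation of smooth functions in Gaussian shift model. arXiv:1911.02010.
14. G. Kerkyacharian and D. Picard. Estimating nonquadratic functionals of a density using Haar wavelets. *Ann. Statist.*, 1996.
15. J. Robins, L. Li, E. Tchetgen and A. van der Vaart. Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections*, 2008.
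16. P. J. Bickel and Y. Ritov. Estimating integrated squared density derivatives: sharp best order of convergence estimates. *Sankhyā A*, 1988.
17. L. Birgé and P. Massart. Estimation of integral functionals of a density. *Ann. Statist.*, 1995.
18. T. T. Cai and M. G. Low. Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Ann. Statist.*, 2011.
19. V. Koltchinskii and M. Zhilova. Efficient estimation of smooth functionals in Gaussian shift models. *Ann. Inst. Henri Poincaré Probab. Stat.*, 2021.
20. A. Cohen, I. Daubechies and P. Vial. Wavelets on the interval and fast wavelet transforms. *Appl. Comput. Harmon. Anal.*, 1993.
21. G. Last and M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press, 2017.

## A Proofs for Sections 2 and 3

### A.1 Geometry of the boundary

Write $B(x,t)$ for a sup-norm ball intersected with $\mathcal X$.

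**Lemma 2.** *There is $r_0\in(0,1)$ such that the following hold on $\mathcal M_0$.*

1. *If $|q(x_0)|\le c_0/2$, some coordinate $i$ satisfies $r_0<x_{0,i}<1-r_0$ and $|\partial_iq|\ge c_0$ on $B(x_0,r_0)$. We call it a good coordinate.*
2. *Suppose $u-q$ and its first partial derivatives are bounded by $c_0/8$. For every ball $B$ of radius $r$ and every $t>0$,*
$$\mathrm{vol}(B\cap\{|u|\le t\})+\int_B(1+|u|/t)^{-2}\le Cr^{d-1}t .$$

*Proof.* Condition 2 gives an $i$ with $x_{0,i}(1-x_{0,i})|\partial_iq(x_0)|\ge c_0/2$. Hence $|\partial_iq(x_0)|\ge2c_0$ and $x_{0,i}(1-x_{0,i})\ge c_0/(4L)$. Since $\nabla q$ is uniformly Hölder continuous, part 1 follows.

For the volume bound, first let $t\le c_0/4$ and $r\le r_0/2$. Choose $x_0$ in the set, if it is nonempty. Each line in the good direction meets the set in length at most $4t/c_0$, so Fubini's theorem applies. Larger $r$ follows by covering, and larger $t$ is trivial. The integral bound follows by summing over dyadic ranges of $|u|/t$. ∎

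*Proof of Lemma 1.* Assume Condition 3. If $|q(x)|\le c_0r_0/2$, the line through $x$ in a good direction contains a zero of $q$ within distance $|q(x)|/c_0$. Since $g$ is Lipschitz, $|g(x)|\le C|q(x)|$. For other $x$ this is trivial. The set $\{q=0\}$ is null, so the margin condition holds with $C_1=C$.

Conversely, suppose $q(x_0)=0$ and $g(x_0)\ne0$. Every nearby line in a good direction has a zero of $q$ near $x_0$. For large $t$, the inequality $|g|\ge C_1t|q|$ holds on a segment of length of order $1/t$ around that zero. Its probability is thus at least of order $1/t$, which rules out $\zeta>2$. ∎

### A.2 Lower bounds

Let $X$ be uniform, and let $\tilde Y\in\{-1,1\}$ have conditional mean $q(X)$. Let $A$ be an independent fair coin and set $Y^\star=A\tilde Y$. Take $Y^\dagger=A$ if $\nu=0$ and $Y^\dagger=Y^\star$ if $\nu=1$. Then
$$\psi=\int q^\nu1\{q>0\}.$$
Write $z=x_1-1/2$. If $\|q-z\|_{C^s}\le1/16$, this distribution lies in $\mathcal M_\nu$ and $q$ increases in $z$. We may reveal every $\tilde Y_i$ to the statistician.

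Fix a small $\tau>0$. In each construction below we give two priors with these properties:

- The resulting laws of the sample are within $\tau$ in total variation.
- The prior means of $\psi$ differ by some $\Delta_n>0$.
- The prior standard deviations of $\psi$ are $o(\Delta_n)$.

By Chebyshev's inequality, $\psi$ lies within $\Delta_n/4$ of its prior mean with probability at least $1-\tau$. Consider the test that chooses the prior mean closer to a given estimator. Its two error probabilities sum to at least $1-\tau$. So, under some $P$, the estimator errs by at least $\Delta_n/4$ with probability at least $(1-3\tau)/2$. This gives $\mathcal R_n\gtrsim\Delta_n$. Below, $c$ is a small constant depending also on $\tau$.

**(a) Moving the boundary.** For $\nu=1$, compare $q=z$ with $q=z+cn^{-1/2}$.

For $\nu=0$, let $\chi$ be a smooth function supported in $(-1/2,1/2)$ and equal to one on $[-1/4,1/4]$. Compare $q=z$ with $q=z+ch^s\chi(z/h)$, where $h=n^{-1/(2s+1)}$.

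In both cases the Kullback–Leibler divergence of the samples is at most $Cc^2$. The gaps are of order $n^{-1/2}$ and $n^{-s/(2s+1)}$, respectively. The latter is the bound of [7].

**A common family.** For an integer $1/h$, divide the slab $\{|z|\le h/2\}$ into $h^{1-d}$ cubes of side $h$ with centers $x^{(l)}$. Let $\varphi$ be smooth and supported in $(-1/2,1/2)^d$, and write its argument as $(v_1,v')$. Consider
$$q(x)=q_0(z)+\delta\sum_l\xi_l\,\varphi\big((x-x^{(l)})/h\big),\qquad\delta=ch^s,\quad|\xi_l|\le1 .$$
The perturbation has $C^s$ norm at most $Cc$. Moreover,
$$\psi=\text{constant}+h^{d-1}\sum_l\Gamma(\xi_l),\qquad|\Gamma|\le C\delta h^\nu,$$
where $h^{d-1}\Gamma(\xi)$ is the change in the contribution of one cube. For independent $\xi_l$, therefore,
$$\mathrm{sd}(\psi)\le Ch^{s+\nu+(d-1)/2}.\tag{3}$$

**(b) Ripples.** We prove the bound $n^{-(4s-2+2\nu)/(4s+d+1)}$. It follows from (a) if $d\le2s-1$, so assume $d>2s-1$.

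Take $q_0=z$, and let $\varphi=(1+v_1)\chi(v_1)\varphi_0(v')$ for a nonzero smooth bump $\varphi_0$. Put $t=\delta\xi/h$. The boundary in a cube is at $v_1=-t\varphi_0/(1+t\varphi_0)$. Hence
$$h^{-1-\nu}\Gamma(\xi)=\begin{cases}\displaystyle\int\frac{t\varphi_0}{1+t\varphi_0}\,dv',&\nu=0,\\[2ex]\displaystyle t\int_{v_1>0}\varphi+\int\frac{t^2\varphi_0^2}{2(1+t\varphi_0)}\,dv',&\nu=1.\end{cases}$$
Both expressions have a nonzero second derivative at $t=0$.

Compare $\xi\equiv0$ with independent random signs. The gap between the prior means is of order $h^{2s-1+\nu}$. It dominates (3) because $d>2s-1$.

Let $\gamma=\delta^2\int\varphi((x-x^{(l)})/h)^2(1-z^2)^{-1}dx\le C\delta^2h^d$. With $\xi'$ an independent copy of $\xi$, the chi-square divergence equals
$$E\Big(1+\gamma\sum_l\xi_l\xi_l'\Big)^n-1\le\exp(n^2\gamma^2h^{1-d}/2)-1\le\exp(Cc^4n^2h^{4s+d+1})-1 .$$
Taking $h\asymp n^{-2/(4s+d+1)}$ proves the bound.

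**(c) A rough inverse.** We prove the bound $\varepsilon_n^{s+\nu}$. It follows from (a) unless $d>2s^2-s$ when $\nu=0$, or $d>2s^2$ when $\nu=1$. In these remaining cases,
$$s+\nu+(d-1)/2>s(s+\nu).\tag{4}$$

Put $k=\lceil\log n\rceil$, $h\asymp(k/n)^{1/(2s+d)}$ and $\varepsilon=\delta/(\pi k)\asymp\varepsilon_n$. Let $H=1-\cos$ if $\nu=0$ and $H=\sin$ if $\nu=1$. Define $q_0$ through its inverse:
$$q_0^{-1}(u)=u+c\varepsilon^sH(u/\varepsilon).$$
If $Q$ is the inverse of $v\mapsto v+c\varepsilon^{s-1}H(v)$, then $q_0(z)-z=-c\varepsilon^sH(Q(z/\varepsilon))$. Each derivative of $H\circ Q$ is bounded uniformly in $n$. Therefore $\|q_0-z\|_{C^s}\le Cc$.

Take $\varphi=\chi(v_1)\varphi_0(v')$, where $0\le\varphi_0\le1$ and $\varphi_0=1$ on a set of measure at least $3/4$. Fix $v'$ and put $u=\delta\xi\varphi_0(v')$. The zero of $q$ on this line is $q_0^{-1}(-u)$, since this point lies where $\chi=1$.

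For $\nu=0$, the contribution of the line changes by $-q_0^{-1}(-u)$. For $\nu=1$, its derivative in $u$ is $h\int_0^\infty\chi-q_0^{-1}(-u)$. In either case,
$$\Gamma(\xi)=(\text{a polynomial of degree at most two})\pm c\varepsilon^{s+\nu}\int\cos\{\pi k\xi\varphi_0(v')\}\,dv'.\tag{5}$$

Let the $k\xi_l$ be independent $\mathrm{Binomial}(k,1/2)$ variables, conditioned to be even under one prior and odd under the other. Their moments of order below $k$ agree, because $\sum_i(-1)^i\binom kii^r=0$ for $r<k$. Where $\varphi_0=1$, the cosine in (5) is $1$ under the first prior and $-1$ under the second. The means of $\psi$ thus differ by at least $c\varepsilon^{s+\nu}$. By (4), this dominates (3).

It remains to bound the total variation. Condition on the features, and consider a cube containing $m$ of them. Relative to $q_0$, its likelihood is $\prod_{i\le m}(1+\xi V_i)$, where
$$V_i=\frac{\delta\tilde Y_i\,\varphi((X_i-x^{(l)})/h)}{1+\tilde Y_i\,q_0(X_{i,1}-1/2)}.$$
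Under $q_0$, the $V_i$ are independent and centered, with variance at most $C\delta^2$.

The difference of the two mixture likelihoods contains only products of at least $k$ distinct $V_i$. These products are orthogonal, and their coefficients are at most one in absolute value. The squared $L^2$ norm of the difference is therefore at most $\sum_{r\ge k}\binom mr(C\delta^2)^r$.

Now $E\binom mr\le(nh^d)^r/r!$, and the cubes are conditionally independent. For small $c$, the total variation is at most
$$h^{1-d}\Big\{\sum_{r\ge k}\frac{(Cc^2k)^r}{r!}\Big\}^{1/2}\le h^{1-d}e^{-k}\to0 .$$

### A.3 Completion of the proofs

*Proofs of Theorems 1–3.* The lower bounds are (a)–(c). The upper bounds follow from Theorem 4, since $D_P$ is uniformly bounded and $(s+1)/(2s+1)>1/2$.

We have $4s/(4s+d+1)\ge1/2$ exactly when $d\le4s-1$. Also, $n^{1/2}\varepsilon_n^{s+1}$ tends to zero if $d\le2s^2$ and to infinity otherwise. This gives the root-$n$ threshold. It also shows that $r_{n,1}=o(n^{-1/2})$ under the hypotheses of Theorem 2. ∎

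*Proof of Proposition 1.* If $d\le2s(1+t)$, use (a). Otherwise repeat (c) with $\nu=1$, $q_0=z$ and $f\propto1+c\varepsilon^t\cos(z/\varepsilon)$. This density is admissible for small $c$.

The derivative in $u$ of a line's contribution is now a constant plus $\int_{-u}^0f$. So (5) holds with a coefficient of order $\varepsilon^{2+t}$. This dominates (3), since $s(2+t)<s+d/2$. The total variation bound is unchanged up to constants because $f\le2$. ∎

*Proof of Corollary 1.* The upper bound follows from Theorem 4 and Chebyshev's inequality. For the lower bound, consider any pair of priors from Section A.2. Under the first mixture, a valid interval meets the $\Delta_n/4$-neighborhoods of both prior means with probability at least $1-2\alpha-3\tau$. On this event its length is at least $\Delta_n/2$. Choose $\tau<(1-2\alpha)/3$. ∎

## B Proofs for Section 4

We return to the notation of Section 4. The lemmas below hold for any $1\le M\le\log n$, and their constants do not depend on $M$ or $c_*$.

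Subtracting a Taylor polynomial of $\theta$ and using polynomial reproduction gives
$$\begin{aligned}\|\partial^\alpha(S_\ell\theta-\theta)\|_\infty&\le C\ell^{s-|\alpha|}&&(|\alpha|\le1),\\ \|\partial^\alpha\theta^0\|_\infty&\le Ch^{1-|\alpha|}&&(1\le|\alpha|\le R+1),\\ \|\partial^\alpha\theta^j\|_\infty&\le C\ell_j^{s-|\alpha|}&&(j\ge1,\ |\alpha|\le R).\end{aligned}\tag{6}$$
In particular, Lemma 2 applies to $q^0=G(\theta^0)$. If $\nu=1$, Lemma 1 gives
$$|W(\theta^0)|\le C(|q^0|+M\varepsilon).\tag{7}$$

We also need a pointwise bound. For $k=1,2$,
$$\big|\nabla^k\Phi_\varepsilon(y)-\nabla^kU(y)-1\{G(y)>0\}\nabla^kW(y)\big|\le C\varepsilon+\frac{C(|W(y)|+\varepsilon)}{\varepsilon^k(1+|G(y)|/\varepsilon)^3}.\tag{8}$$
To see this, note that $\Phi(y-u)$ differs from the smooth function $U(y-u)+1\{G(y)>0\}W(y-u)$ by at most $C(|W(y)|+|u|)1\{|G(y)|\le C|u|\}$. The last indicator is at most $C(1+|u|/\varepsilon)^3(1+|G(y)|/\varepsilon)^{-3}$. Integrating against $\nabla^k\kappa_\varepsilon(u)$ gives (8).

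### B.1 Approximation error

**Lemma 3.** $\big|\int\Phi_\varepsilon(S_{\ell_J}\theta)-\psi(P)\big|\le C\varepsilon^\beta$.

*Proof. Step 1: smoothing.* Let $F(y)=\int\Phi(\theta(x)-y)\,dx$. Then $\int\Phi_\varepsilon(\theta)=\int\kappa_\varepsilon F$ and $F(0)=\psi(P)$.

We claim that, for $|y|\le c$, $F(y)$ is a polynomial with bounded degree and coefficients plus $O(|y|^\beta)$. We may then drop the terms of degree at least $\beta$, and the expansion extends to all $y$ because $F$ is bounded. The vanishing moments of $\kappa$ give $|\int\Phi_\varepsilon(\theta)-\psi(P)|\le C\varepsilon^\beta$.

To prove the claim, take a fixed smooth partition of unity $\{\chi\}$ with small supports. The contribution of $U$ is smooth in $y$. So is the contribution of any patch on which $|q|$ exceeds a small constant.

Any other patch has a good coordinate. If the constant and the supports are small enough, each line through the patch in that direction has exactly one zero of $q$ in the ball of Lemma 2, and it lies in the concentric ball of half the radius. Parametrize the line by $v$, with this zero at $v=0$ and $q$ increasing.

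Let $\tau(y)=O(|y|)$ be the root of $G(\theta(v)-y)$. Replacing $\theta$ by its Taylor polynomial at zero moves this root by $O(|y|^s)$ and makes it smooth in $y$. Hence $\tau(y)=P_1(y)+O(|y|^s)$ for a polynomial $P_1(y)=O(|y|)$. Similarly,
$$V(v,y):=\chi(v)W(\theta(v)-y)=P_2(v,y)+O\big((|v|+|y|)^s\big)$$
for a polynomial $P_2$. If $\nu=1$, then $V(0,0)=0$. In both cases, therefore, $|P_2|\le C|y|^\nu$ for $|v|\le C|y|$.

The line contributes $\int_0^\infty V\,dv-\int_0^{\tau(y)}V\,dv$. The first integral is smooth in $y$. The second equals
$$\int_0^{P_1(y)}P_2(v,y)\,dv+O(|y|^{s+\nu}).$$
All bounds are uniform over the lines, so integration proves the claim.

*Step 2: projection.* By (8) and Lemmas 1 and 2,
$$\int\sup_{|u|\le C\varepsilon}|\nabla^{1+\nu}\Phi_\varepsilon(\theta+u)|\le C+\frac C\varepsilon\int(1+|q|/\varepsilon)^{-2}\le C.\tag{9}$$
Since $\|S_{\ell_J}\theta-\theta\|_\infty\le C\varepsilon^s$, the mean value theorem settles $\nu=0$.

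For $\nu=1$, the second-order Taylor remainder is $O(\varepsilon^{2s})$. Put $u=\nabla\Phi_\varepsilon(\theta)$. By orthogonality, the first-order term has absolute value
$$\Big|\int(u-S_{\ell_J}u)\cdot(\theta-S_{\ell_J}\theta)\Big|\le C\varepsilon^s\,\ell_J\|\nabla_xu\|_{L^1}\le C\varepsilon^{s+1}.$$
Here we used (9) and $\|u-S_\ell u\|_{L^1}\le C\ell\|\nabla u\|_{L^1}$, which follows from the kernel bounds and reproduction of constants. ∎

### B.2 Cancellation across the boundary

Define $\omega_\ell=\ell+(1+|q^0|/\ell)^{-2}$. Its values at points within distance $C\ell$ are comparable. By Lemma 2,
$$\int_{B(x,t)}\omega_\ell\le C\ell\,t^{d-1},\qquad\int_{\mathcal X}\omega_\ell\le C\ell.\tag{10}$$

**Lemma 4.** *Let $\varepsilon\le\ell\le h$ and $t\ge\ell$. Suppose $\phi$ vanishes outside $B(x_*,t)$ and has continuous derivatives satisfying $|\partial^\alpha\phi|\le\ell^{-|\alpha|}$ for $|\alpha|\le R$. If $|\gamma|=k\ge1+\nu$, then*
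$$\Big|\int\phi\;(\partial^\gamma\Phi_\varepsilon)(\theta^0)\Big|\le C^kM\varepsilon^{-k}\,\ell^\nu(\varepsilon/\ell)^{k\wedge R}\int_{B(x_*,Ct)}\omega_\ell .$$

*Proof.* A partition of unity at scale $\ell$ reduces the claim to $t=\ell$. Put $F(y)=\int\phi(x)\Phi(\theta^0(x)-y)\,dx$, so that the integral of interest is $\int(\partial^\gamma\kappa_\varepsilon)F$.

We first show that, for $|y|\le c$, $m\le R$ and a large constant $C'$,
$$|\nabla^mF(y)|\le C\ell^d+C\ell^{d-m}\big(|W(\theta^0(x_*))|+\ell+|y|\big)\,1\{|q^0(x_*)|\le C'(\ell+|y|)\}.\tag{11}$$
The contribution of $U$ is $O(\ell^d)$. If the indicator is zero, then $G(\theta^0(x)-y')$ has constant sign for $x$ in the support and $y'$ near $y$. The contribution of $W$ is then $O(\ell^d)$ too.

If the indicator is one, then $|q(x_*)|\le c_0/2$, so there is a good coordinate $i$. Set
$$\tilde G(v,u)=\ell^{-1}G\big(\theta^0(x_*+\ell v)-y-\ell u\big),\qquad V(v,u)=\phi(x_*+\ell v)\,W\big(\theta^0(x_*+\ell v)-y-\ell u\big).$$
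Consider $|v|\le1$ and $u$ near zero. By (6), the derivatives of $\tilde G$ of orders $1,\dots,R+1$ are bounded, and $|\partial_{v_i}\tilde G|\ge c_0/2$. The derivatives of $V$ of orders $0,\dots,R$ are at most $C(|W(\theta^0(x_*))|+\ell+|y|)$.

The support of $\phi$ avoids the faces $x_i\in\{0,1\}$. The one-dimensional Leibniz rule therefore gives, for each coordinate of $u$,
$$\partial_u\int V\,1\{\tilde G>0\}\,dv=\int\Big\{\partial_uV-\partial_{v_i}\Big(V\,\frac{\partial_u\tilde G}{\partial_{v_i}\tilde G}\Big)\Big\}1\{\tilde G>0\}\,dv .$$
Iterating $m$ times and undoing the scaling proves (11).

Let $r=k\wedge R\ge1+\nu$ and $\mathcal A=M\ell^{d+\nu-r}\omega_\ell(x_*)$. Note that $\mathcal A\ge\ell^d$. When the indicator in (11) is one, the factor in parentheses before it is at most $CM\ell^\nu(1+|y|/\ell)$; for $\nu=1$ this uses (7). The indicator itself is at most $C(1+|y|/\ell)^2\omega_\ell(x_*)$. Hence
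$$|\nabla^mF(y)|\le C\mathcal A(1+|y|/\varepsilon)^3\qquad(m\le r,\ |y|\le c).$$

Thus $F$ differs from its Taylor polynomial of degree $r-1$ at zero by at most $C\mathcal A|y|^r(1+|y|/\varepsilon)^3$. This also holds for $|y|>c$, because $|F|\le C\ell^d$ and the Taylor coefficients are $O(\mathcal A)$.

The function $\partial^\gamma\kappa_\varepsilon$ annihilates that polynomial. Also, $\int|\partial^\gamma\kappa(y)|(1+|y|)^{R+3}dy\le C^k$, because $\kappa$ has a smooth, compactly supported Fourier transform. The integral is therefore at most $C^k\mathcal A\,\varepsilon^{r-k}$, as required. ∎

### B.3 Size and noise of one term

For the analysis, extend the sample to an infinite independent sequence. The next lemma is a special case of the Poisson Fock space identity [21].

**Lemma 5.** *Let $T(Q)=\int e^{Qv}\lambda(dv)$, where $\lambda$ is a finite complex measure on a uniformly bounded family of functions. Then $\tilde T=\int\prod_{i\le N}(1+v(O_i)/\bar n)\,\lambda(dv)$ has mean $T(P)$, and*
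$$E|\tilde T-T(P)|^2=\sum_{m\ge1}\frac{\|T^{(m)}\|_{L^2(P^m)}^2}{m!\,\bar n^m},$$
*where $T^{(m)}(o_1,\dots,o_m)=\partial_{t_1}\cdots\partial_{t_m}T(P+\sum_it_i\delta_{o_i})|_{t=0}$.*

*Proof.* By the Poisson generating function, the product has mean $e^{Pv}$. The covariance of the products for $v$ and $v'$ is $e^{Pv+P\bar v'}(e^{P(v\bar v')/\bar n}-1)$. Expand the last exponential and integrate. ∎

The lemma applies to $(T_{\mathbf j},\hat T_{\mathbf j})$, by writing the $t$-derivatives in the definition of $\hat T_{\mathbf j}$ as Cauchy integrals. In particular, $\hat T_{\mathbf j}$ is unbiased for $T_{\mathbf j}$. In the same way it applies after subtracting a linear functional $Q\mapsto Q\Lambda$, whose estimator is $\bar n^{-1}\sum_{i\le N}\Lambda(O_i)$.

Define
$$w_k=\sum_{i=0}^k\frac{M^{i/2}}{\sqrt{i!}}\frac{M^{k-i}}{(k-i)!},\qquad\Lambda^j(O)=Z\cdot\int K^j(x,X)\,\nabla\Phi_\varepsilon(\theta^0(x))\,dx .$$
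By Cauchy–Schwarz, $\sum_ix^i/\sqrt{i!}\le\sqrt2\,e^{x^2}$. So for each $C$ there is $C'$ with $\sum_kC^kw_k\le e^{C'M}$.

**Lemma 6.** *Let $\mathbf j\in\{1,\dots,J\}^k$ and $\ell=\ell_{\mathbf j}$. If $k\ge1+\nu$, then*
$$|T_{\mathbf j}|/k!\le C^kMw_k\,\ell^{1+\nu}(\varepsilon/\ell)^{k\wedge R}\,2^{-s|\mathbf j|},\tag{12}$$
$$\mathrm{sd}(\hat T_{\mathbf j})/k!\le C^ke^{CM}w_k\,\ell^{1+\nu}(\varepsilon/\ell)^{k\wedge R}\,\ell^{(d-1)/2}2^{d|\mathbf j|/2}.\tag{13}$$
*If $k\le\nu$, (13) holds with $1+\nu$ in place of $k\wedge R$, provided that for $\nu=1$ we first subtract $\bar n^{-1}\sum_{i\le N}\Lambda^{|\mathbf j|}(O_i)$ from $\hat T_{\mathbf j}$.*

*Proof.* The tuning gives
$$\ell_j^s=M\varepsilon\,2^{-sj},\qquad(\bar n\ell_j^d)^{-1/2}\le C\sqrt M\,\varepsilon\,2^{dj/2}.\tag{14}$$
Expand $T_{\mathbf j}$ in coordinates, and apply Lemma 4 to the products of components of the $\theta^{j_l}$. The $6^k$ coordinates and the factor $k^R$ from the product rule are absorbed in $C^k$. Then (6), (10) and (14) give (12).

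For (13), consider $T_{\mathbf j}^{(m)}$. Each derivative acts either on one of the linear factors $\theta^{j_l}$ or on the argument $\theta^0$. Let $I\subset\{1,\dots,k\}$ index the differentiated linear factors, and put $i=|I|$ and $m_0=m-i$. For each $I$ there are $m!/m_0!$ terms. Up to the order of the $m$ observations, each equals
$$H_{I,m_0}=\int\nabla^{k+m_0}\Phi_\varepsilon(\theta^0(x))\Big[(\theta^{j_l}(x))_{l\notin I},\ (Z_lK^{j_l}(x,X_l))_{l\in I},\ (Z_l'K^0(x,X_l'))_{l\le m_0}\Big]dx .$$
When $\nu=1$, the only terms with $k+m_0=1$ are the subtracted functions $\Lambda^{|\mathbf j|}$. So we may assume $k+m_0\ge1+\nu$.

Let $t_1\le\dots\le t_m$ be the scales of the $m$ kernels, and let $X_*$ be the feature attached to scale $t_1\ge\ell$. Put $r=(k+m_0)\wedge R$ and $u(x)=\ell^{-1}\int_{B(x,Ct_1)}\omega_\ell$. Lemma 4 gives
$$|H_{I,m_0}|\le(C/\varepsilon)^{k+m_0}M\ell^{1+\nu}(\varepsilon/\ell)^r\,u(X_*)\prod_{l\notin I}\ell_{j_l}^s\prod_{l=1}^mt_l^{-d}.$$

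By (10), $\sup u\le Ct_1^{d-1}$ and $\int u\le Ct_1^d$. Hence $\int u^2\le Ct_1^{2d-1}$. Also, $H_{I,m_0}$ vanishes unless each other feature lies within $Ct_l$ of $X_*$, where $t_l$ is its scale. Each of these events has probability at most $Ct_l^d$. Using (14), we obtain
$$\frac{\|H_{I,m_0}\|_{L^2(P^m)}}{\bar n^{m/2}}\le C^{k+m_0}M^{1+k-i+m/2}\,\ell^{1+\nu}(\varepsilon/\ell)^r\;t_1^{(d-1)/2}\prod_{l\in I}2^{dj_l/2}.$$

We claim that
$$t_1^{(d-1)/2}\prod_{l\in I}2^{dj_l/2}\le\ell^{(d-1)/2}2^{d|\mathbf j|/2}.$$
This is clear if $t_1=\ell$. Otherwise an index with the largest level $j$ lies outside $I$, and $t_1\le h=2^j\ell$. The unused factor $2^{dj/2}$ then suffices.

Finally, apply Lemma 5 and the triangle inequality. The coefficient of each normalized norm is
$$\frac{\sqrt{m!}}{m_0!}\le2^{m/2}\sqrt{\frac{i!}{m_0!}}.$$
Summing over $m_0$ gives a factor $e^{CM}$. Summing over the $\binom ki$ sets $I$ of each size, and dividing by $k!$, gives $C^kw_k$. Since $\varepsilon\le\ell$, we may lower $r$ to the exponent stated in the lemma. ∎

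### B.4 Summation over scales

Define
$$\vartheta=\frac{d-1}{2s+d},\qquad b=s(1-\vartheta),\qquad h_k=h^{1/(1-\vartheta/k)},\qquad\rho_k=\frac{1+\nu+k(s-1)}{1-\vartheta/k}.$$
Then $h_1\le h_k\le h$, and
$$h_1^b=h^s,\qquad h_1^{2s+1}=h^{2s+d},\qquad h_1^\beta=h^{\rho_1}.$$
The two exponents on the right of (1) are $\rho_1/(2s+d)$ and $\rho_2/(2s+d)$.

Fix $0<\eta<\min\{R-\beta,1-\vartheta\}$. For $\mathbf j\in\{1,2,\dots\}^k$, put $\ell=\ell_{\mathbf j}$, $\sigma=k\wedge(\beta+\eta)$, and
$$e(\mathbf j)=\ell^{1+\nu}(h^s/\ell)^\sigma\min\big\{2^{-s|\mathbf j|},\ \ell^{(d-1)/2}2^{d|\mathbf j|/2}\big\}.$$

**Lemma 7.** *There is $\eta'>0$ such that, for every $k\ge1+\nu$,*
$$\sum_{\mathbf j\in\{1,2,\dots\}^k}e(\mathbf j)\le C^k\Delta,\qquad\Delta:=h^{\rho_1}+h^{\rho_2}+h^{s\beta+\eta'}.$$
*If $(\nu,s,d)=(0,2,6)$, the bound has an extra factor $\log(1/h)$.*

*Proof.* Let $i=|\mathbf j|-\max_lj_l$. Substituting $2^{-\max_lj_l}=\ell/h$ gives
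$$e(\mathbf j)=\ell^\beta(h^s/\ell)^{\sigma-1}2^{-si}\min\Big\{1,\big[(h_1/\ell)^{1-\vartheta}2^i\big]^{s+d/2}\Big\}.\tag{15}$$
Hence, for every $b'\in[0,b]$,
$$e(\mathbf j)\le\ell^\beta(h^s/\ell)^{\sigma-1}(h_1/\ell)^{b'}\,2^{-s(1-b'/b)i}.\tag{16}$$
For fixed $\ell$ and $b'<b$, the last factor sums to at most $C^k$ over the remaining indices. All sums over $\ell$ below are dyadic.

*Case $k=1$.* Here $e=\ell^\beta\min\{1,(h_1/\ell)^{s+1/2}\}$ with $\beta=s$. The sum is $O(h_1^\beta)$.

*Case $k>\beta$.* Now $\sigma=\beta+\eta$. Suppose first that $b\ge1$, so that $h^s\le h_1$. Use (16) with $b'=0$ for $\ell\le h_1$ and with $b'=1-\eta/2$ for $\ell>h_1$. The sum is at most
$$C^kh^{s(\beta+\eta-1)}h_1^{1-\eta}\le C^kh_1^\beta.$$
If $b<1$, use $b'=b-\eta$ throughout. The power of $\ell$ is $1-b>0$, so the sum is at most
$$C^kh^{s(\beta+\eta-1)}h_1^{b-\eta}h^{1-b}=C^kh^{s\beta+(1-b)(1-s\eta/b)}.$$
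This exponent exceeds $s\beta$.

*Bounds for $2\le k\le\beta$.* Now $\sigma=k$. Put $a=\beta+1-k-b$. We have three bounds:
$$\text{(A)}\ \ e\le h^{s(k-1)}\ell^{\beta+1-k},\qquad\text{(B)}\ \ e\le h^{sk}\ell^{a},\qquad\text{(C)}\ \ e\le h^{k(s+d/2)}\ell^{1+\nu-k+(d-1)/2-dk/2}.$$
The first two are (16) with $b'=0$ and $b'=b$. The third follows from the definition of $e$ and $2^{|\mathbf j|}\le(h/\ell)^k$.

The power of $\ell$ is positive in (A) and negative in (C). At $\ell=h_1$, (A) and (B) both equal $h_1^{\beta+(k-1)(b-1)}$. At $\ell=h_k$, (B) and (C) both equal $h^{\rho_k}$. We use (A) below $h_1$, (B) between $h_1$ and $h_k$, and (C) above $h_k$.

*Case $k=2\le\beta$.* For fixed $\ell$, (15) is the minimum of an increasing and a decreasing geometric sequence in $i$. Its sum is thus at most a constant times its largest term. The sum over $\ell$ depends on the sign of $a=\beta-1-b$.

- If $a>0$, it is $O(h^{\rho_2})$.
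- If $a\le0$ and $b>1$, it is $O(h_1^{\beta+b-1}\log(1/h))=O(h^{\rho_1})$.
- If $a\le0$ and $b\le1$, then $\beta=2$ and $b=1$. This means $(\nu,s,d)=(0,2,6)$, and the sum is $O(h^{\rho_1}\log(1/h))$.

*Case $3\le k\le\beta$.* At most $kj^{k-1}$ indices have largest level $j$. So summation costs at most a power of $\log(1/h)$. If $a<0$, then $b>1$, and the factor $h_1^{(k-1)(b-1)}$ absorbs the logarithms. If $a\ge0$, the sum is at most $h^{\rho_k}$ times a power of $\log(1/h)$. It therefore suffices to show that
$$\rho_k>\min\{\rho_2,s\beta\}.\tag{17}$$

Since $\vartheta<1$,
$$\frac{\rho_k}{\rho_2}>\frac{1+(k-2)(s-1)/(2s-1+\nu)}{1+(k-2)/k}.$$
The right side is at least one when $s\ge2+\nu$. The only remaining case is $\nu=1$, $k=3$ and $2\le s<3$. There, failure of (17) would give
$$\frac{6(s-1)}{5s-3}\le\vartheta\le\frac{3(s-1)^2}{s(s+1)}.$$
This implies $(3s-1)(s-3)\ge0$, a contradiction. ∎

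### B.5 Proof of Theorem 4

*Combining the terms.* Let $k\ge1+\nu$. An index is retained exactly when the second entry of the minimum in $e(\mathbf j)$ is no larger than the first. Use (13) for the retained indices and (12) for the others. Since $\varepsilon\le\ell$ and $\varepsilon\le h^s$, we have $(\varepsilon/\ell)^{k\wedge R}\le(h^s/\ell)^\sigma$. By Lemma 7, these indices contribute at most $e^{CM}\Delta$ to the root mean square error.

Next consider $k\le\nu$, omitting the factor $e^{CM}$. If $\nu=0$, Lemma 6 gives
$$\varepsilon h^{(d-1)/2}\le h^{s+d/2}h_1^{-1/2}=h^{\rho_1}.$$
If $\nu=1$, after subtracting the linear terms it gives
$$\sum_{j=0}^J\varepsilon^2h^{d/2}\ell_j^{-1/2}\le Ch_1^{s+1/2}h^{s/2}.$$
The last product is a weighted geometric mean of $h^{\rho_1}$ and $h^{s\beta}$ with both weights positive. It is therefore at most $\Delta$, after decreasing $\eta'$ if necessary.

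Let $\Lambda=\sum_{j=0}^J\Lambda^j$. Together with (2) and Lemma 3, these bounds give
$$\Big\|\hat T-\psi(P)-\nu\Big\{\frac1{\bar n}\sum_{i\le N}\Lambda(O_i)-P\Lambda\Big\}\Big\|_2\le C\varepsilon^\beta+e^{CM}\Delta,\tag{18}$$
with an extra logarithm in the exceptional case.

If (1) fails, then $M=1$ and $s\beta\ge\min\{\rho_1,\rho_2\}$. The right side of (18) is $O(h^{\rho_1}+h^{\rho_2})$.

If (1) holds, every exponent in $\Delta$ exceeds $s\beta$. Since $e^{CM}=n^{Cc_*}$, a small $c_*$ makes the right side $O(\varepsilon^\beta)=O(\varepsilon_n^\beta)$.

In both cases the bound is $O(r_{n,\nu})$.

*Identifying the linear term.* Let $\nu=1$ and $u_0=\nabla U(\theta)+1\{q>0\}\nabla W(\theta)$. Differentiating the rational functions that define $U$ and $W$ gives
$$Z\cdot u_0(X)=D_P(O)+\psi(P).$$
On the other hand, $\Lambda(O)=Z\cdot S_{\ell_J}[\nabla\Phi_\varepsilon(\theta^0)](X)$.

By (7), the right side of (8) with $k=1$ and $y=\theta^0(x)$ is at most $C\varepsilon+CM(1+|q^0|/\varepsilon)^{-2}$. Its $L^2$ norm is $O(M\sqrt\varepsilon)=o(1)$. Further, $\theta^0\to\theta$ uniformly, and the signs of $q^0$ and $q$ differ on a set of measure $O(h^s)$. Hence $\nabla\Phi_\varepsilon(\theta^0)\to u_0$ in $L^2$.

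Also, $S_{\ell_J}u_0-u_0$ is bounded everywhere and is $O(\varepsilon)$ where $|q|>C\varepsilon$. Since $S_{\ell_J}$ is a contraction in $L^2$,
$$\sup_{P\in\mathcal M_1}\|\Lambda-D_P-\psi(P)\|_{L^2(P)}\to0 .$$
Thus (18) becomes
$$\Big\|\hat T-\frac1{\bar n}\sum_{i\le N}\{D_P(O_i)+\psi(P)\}\Big\|_2\le Cr_{n,1}+o(n^{-1/2}).\tag{19}$$

*Removing the Poisson sample size.* The event $n/2\le N\le n$ fails with probability at most $e^{-cn^{1/3}}$. Its complement contributes negligibly, because $\hat\psi_n=0$ there and $\psi$ and $D_P$ are bounded. On the event itself,
$$|\hat\psi_n-\psi(P)|\le2|\hat T-\psi(P)|+2|N-\bar n|/n.$$
With (18), this proves part 1.

For part 2, multiply the random variable in (19) by $\bar n/N\le2$. This compares $\hat\psi_n-\psi(P)$ with $N^{-1}\sum_{i\le N}D_P(O_i)$. Given $N\le n$, this average differs from $n^{-1}\sum_{i\le n}D_P(O_i)$ by a centered variable with variance $(1/N-1/n)PD_P^2$. The expectation of this variance on the event is $O(n^{-4/3})=o(1/n)$, which proves part 2. ∎
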